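\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem*{The*}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Fac}{Observation}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cC}{\check{C}}
\newcommand{\cS}{\check{\Sigma}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Nested cones and SYZ geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a hyperbolic affine sphere to every nested pair of convex cones. For polyhedral cones it continues by reflections to a sphere with a set of codimension two removed, and an inequality between the facet normals makes its monodromy integral. For every $N\geq 3$ this gives infinitely many topologically distinct semi-flat Calabi--Yau $N$-folds with focus-focus monodromy along the discriminant. Mirror symmetry exchanges the two cones. For $N=3$ we obtain a bijection between transverse pairs of nested polygons and real cyclic Higgs bundles whose cubic differential has simple poles on a circle.
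\end{abstract}

\maketitle

\section{Introduction}

Strominger, Yau, and Zaslow \cite{SYZ} proposed that mirror Calabi--Yau manifolds are dual special Lagrangian torus fibrations over a common base. The leading approximation to this picture is semi-flat geometry \cite{Hi}, \cite{Le}. One starts from an $N$-manifold $B$ with a flat torsion-free connection $\nabla$, a parallel volume form, and a \emph{Monge--Amp\`ere metric}: a Riemannian metric locally of the form $\nabla d\phi$ with $\det\nabla d\phi=1$. If the monodromy is \emph{integral}, that is, preserves a lattice bundle $\Lambda\subset TB$, then $X=TB/\Lambda$ is a Ricci-flat K\"ahler manifold fibered by special Lagrangian tori. Its mirror is $T^*B/\Lambda^*$, obtained by the Legendre transform.

The bases of interest are complements of a discriminant of codimension two. Around a general point of the discriminant one expects \emph{focus-focus} monodromy, a transvection $\mathrm{I}+v\otimes\beta$ with $\beta(v)=0$. In the transverse directions the metric should grow logarithmically \cite{GW}, \cite{GS}. So there are three requirements: the Monge--Amp\`ere equation, the correct local monodromy, and global integrality.

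Affine spheres meet the first requirement. Loftin, Yau, and Zaslow \cite{LYZ}, using a construction of Baues and Cort\'es \cite{BC}, obtained Monge--Amp\`ere metrics on cones over elliptic and hyperbolic affine spheres. Heller, Ouyang, and Pedit \cite{HOP} achieved integrality for infinitely many hyperbolic affine spheres on the thrice-punctured sphere, by combining non-Abelian Hodge theory with the solution of a Diophantine equation. In their examples the local monodromy is a single Jordan block of size three, and the punctures are complete cusps. Loftin \cite{Lo} had earlier obtained the correct local behavior for two-dimensional bases from cubic differentials with simple poles, but without integrality. All of these methods rely on a Riemann surface. Without a discriminant, closed hyperbolic affine spheres with integral monodromy correspond to the cusp singularities of Tsuchihashi \cite{Ts}, and beyond the arithmetic ones very few are known in higher dimensions \cite{Is}, \cite{ADLM}.

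We show that hyperbolic affine spheres meet all three requirements, in every dimension and in infinitely many ways. Instead of solving the equation first and then searching for integral monodromy, we prescribe the monodromy through a boundary condition. Let $V$ be a real vector space of dimension $N$. Call convex cones $C\subset V$ and $\cC\subset V^*$ \emph{nested} if the pairing is positive on all non-zero vectors of their closures. We prove that there is exactly one hyperbolic affine sphere that spans $C$ and whose conormals span $\cC$. The limiting case where $\cC$ is the dual cone of $C$ is the theorem of Cheng and Yau \cite{CY}.

Suppose now that $C=\{\alpha_i>0\}$ and $\cC=\{v_j>0\}$ are polyhedral, with $\alpha_i\in V^*$ and $v_j\in V$. Along the part of the facet $\alpha_i=0$ whose conormals lie in the facet $v_j=0$, the affine sphere continues smoothly by the reflection
\begin{equation}\label{eq:sigma}
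\sigma_{ij}=\mathrm{I}-\frac{2}{\alpha_i(v_j)}\,v_j\otimes\alpha_i\,,
\end{equation}
and only pairs with $\alpha_i(v_j)<0$ occur. Two copies of the affine sphere therefore close up to a topological sphere. Where $i$ or $j$ changes, the monodromy is a product of two reflections that share their vector or their hyperplane, which is a transvection. Integrality reduces to an inequality.

\begin{The*}
Let $N\geq3$ and let $L\subset V$ be a lattice. Let $(C,\cC)$ be a nested pair of polyhedral cones with facet normals $\alpha_i\in L^*$ and $v_j\in L$ satisfying $\alpha_i(v_j)\geq-2$. Then there is a semi-flat Calabi--Yau $N$-fold $X(C,\cC)$, fibered by special Lagrangian tori over the complement of a closed set of codimension two in $S^N$. Its mirror is $X(\cC,C)$.

For every $N$, infinitely many pairwise non-homotopy equivalent manifolds arise in this way for which the discriminant is a polyhedron with focus-focus monodromy around each of its top-dimensional cells.
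\end{The*}

This is proved in Theorems~\ref{thm:double} and \ref{thm:integral}. For $N=3$ we then return to Higgs bundles. Theorem~\ref{thm:higgs} shows that the Pick differential is a bijection from transverse pairs of nested polygons to real cubic differentials with simple poles on the boundary of a disk. It also shows that the metric has the expected logarithmic growth. This is an analog, for surfaces with focus-focus points, of the correspondence of Dumas and Wolf \cite{DW} between convex polygons and polynomial cubic differentials.

Several ingredients come from earlier work. The weak existence step is standard and is close to the Minkowski problems in cones of Schneider \cite{Sch}. Boundary regularity is obtained by adapting Caffarelli's centered sections \cite{Ca2}. Building projective manifolds from linear reflections goes back to Vinberg \cite{Vi}; here the vector of the reflection is allowed to change along a facet. Monge--Amp\`ere metrics on the singular affine spheres that come from compact Calabi--Yau hypersurfaces were constructed, with the help of permutation symmetry, in \cite{Li}, \cite{HJMM}, \cite{AHJMM}. Collins, Firester, and Tong \cite{CFT} study a boundary value problem for pairs of cones which has the elliptic sign.

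We should also say what is not proved. As in \cite{HOP}, our bases are cones over hyperbolic affine spheres. For $N=3$ their vertices have at least six legs, so they are not the trivalent vertices of \cite{GS}. We do not claim that these metrics are limits of compact Calabi--Yau manifolds. The question in \cite{Is} about examples with empty discriminant is not settled here.

\section{Affine spheres, nested cones, and K\"ahler metrics}

\subsection{Affine spheres as level sets}
Let $V$ have dimension $N=n+1\geq3$ and a volume form $\det$, and give $V^*$ the dual volume form. Let $\psi>0$ be smooth and homogeneous of degree one on an open cone, with Hessian negative definite transversally to the rays. The level set $\{\psi=1\}$ carries the metric $g=-\Hess\psi$ and the \emph{conormal map} $\nu=d\psi$.

The level set is a hyperbolic affine sphere, with the position vector as affine normal and with Blaschke metric $g$, precisely when $\vol_g$ is the contraction of $\det$ with the position vector. Since $\Hess(\psi^2/2)=d\psi^2+\psi\Hess\psi$, this means
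\begin{equation}\label{eq:sphere}
|\det\Hess(\psi^2/2)|=1\,.
\end{equation}
Let $A=\{\ell=1\}$ be an affine hyperplane, with the Lebesgue measure obtained by contracting $\det$ with the position vector. In terms of $u=\psi|_A$ we have
\begin{equation}\label{eq:chart}
\det(-D^2u)=u^{-n-2}\,,\qquad g=-\frac{D^2u}{u}\,.
\end{equation}
Equation \eqref{eq:sphere} is invariant under the Legendre transform of $\psi^2/2$. Hence the image of $\nu$ is again a hyperbolic affine sphere, with the same Blaschke metric and with conormal map $\nu^{-1}$.

\subsection{Coning and mirror symmetry}
An \emph{affine sphere structure} on an oriented $n$-manifold $M$ is an atlas of embeddings into $V$ as such hypersurfaces, whose transition maps are linear with determinant $\pm1$. The conormal maps define a second such structure, modeled on $V^*$. The charts $(x,r)\mapsto rx$ make $B=M\times(0,1)$ a flat affine manifold with a parallel volume form. We recall the coning construction of \cite{BC}, \cite{LYZ}, \cite[Lemma 1]{HOP} in a form that displays its symmetry.

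\begin{Lem}\label{lem:cone}
Define $\check r$ by $r^N+\check r^N=1$ and let $\phi=-\int_0^r\check r\,dr$. Then
\begin{equation}\label{eq:horn}
\nabla d\phi=-dr\,d\check r+r\check r\,g=(r/\check r)^n\,dr^2+r\check r\,g
\end{equation}
is a Monge--Amp\`ere metric on $B$. Its Legendre dual is obtained by the same construction from the conormal structure, with radial coordinate $\check r$.
\end{Lem}

\begin{proof}
In a chart we have $r=\psi$, $\Hess\psi=-rg$, and $d\phi=-\check r\,\nu$. Together with $d\check r=-(r/\check r)^ndr$ this gives \eqref{eq:horn}. The volume form of this metric is $r^ndr\wedge\vol_g$, which is the parallel one. The dual affine coordinates are $-d\phi=\check r\,\nu$, and \eqref{eq:horn} is symmetric in $r$ and $\check r$.
\end{proof}

\subsection{The affine sphere of a nested pair}
From now on a \emph{cone} is a non-empty open convex cone whose closure contains no line, and $C^*$ denotes the open dual cone of $C$.

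\begin{Def}
Cones $C\subset V$ and $\cC\subset V^*$ are \emph{nested} if $\langle y,x\rangle>0$ for all non-zero $x\in\overline C$ and all non-zero $y\in\overline{\cC}$.
\end{Def}

Equivalently, $\overline C\setminus\{0\}\subset\cC^*$. The condition is symmetric in the two cones.

\begin{The}\label{thm:nested}
Let $(C,\cC)$ be nested. There is a unique function $\psi\colon\overline C\setminus\{0\}\to(0,\infty)$, homogeneous of degree one, with the following properties:
\begin{enumerate}[(i)]
\item $\psi$ is concave and $C^1$ up to the boundary;
\item $\psi$ is smooth on $C$ and solves \eqref{eq:sphere};
\item $\nu=d\psi$ maps the closed ball $\Sigma=\{\psi=1\}$ homeomorphically onto a set $\cS\subset\overline{\cC}$ that meets every ray of $\overline{\cC}$ exactly once.
\end{enumerate}
Moreover, $\cS$ is the affine sphere of the pair $(\cC,C)$, and its conormal map is $\nu^{-1}$.
\end{The}

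For a concave function $u$, let $\mu_u(E)$ be the Lebesgue measure of the set of slopes of supporting affine functions at points of $E$. We use the following standard facts \cite[Chapter 2]{Fi}.
\begin{itemize}
\item On a bounded convex domain, every finite measure equals $\mu_u$ for a unique concave $u$ vanishing on the boundary, and $u$ depends continuously on the measure.
\item If $\mu_{u_1}\leq\mu_{u_2}$ on a bounded open set and $u_1\leq u_2$ on its boundary, then $u_1\leq u_2$ inside.
\item The slopes which support $u$ at two different points form a null set.
\item If $u$ vanishes on the boundary of a bounded convex domain $S$, then Alexandrov's estimate
$u(x)^n\leq c_n(\operatorname{diam}S)^{n-1}\dist(x,\partial S)\,\mu_u(S)$ holds.
\end{itemize}
We also use that a strictly concave solution of $\mu_u=u^{-n-2}dx$ with $u>0$ is smooth. This follows from Caffarelli's interior $C^{2,\gamma}$ estimate \cite{Ca1} and Schauder theory.

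\begin{proof}
Choose $\ell\in\cC$ and put $A=\{\ell=1\}$, $P=C\cap A$, and $R=\cC^*\cap A$. These are bounded convex domains with $\overline P\subset R$.

\begin{Fac}\label{fac:dirichlet}
There is a unique concave $u\in C(\overline R)$, positive in $R$, with
\begin{equation}\label{eq:dirichlet}
\mu_u=u^{-n-2}\,1_P\,dx\,,\qquad u|_{\partial R}=0\,.
\end{equation}
\end{Fac}

There is $c>0$ such that every non-negative concave function on $R$ is at least $c$ times its maximum on $\overline P$. For $w\in C(\overline P)$ with $c\leq w\leq1$, let $Tw$ be the solution of $\mu_{Tw}=w^{-n-2}1_P\,dx$ with zero boundary values. The map $w\mapsto(Tw/\max Tw)|_{\overline P}$ is a continuous self-map of this convex set, and its image is uniformly Lipschitz. By Schauder's theorem it has a fixed point $w$, and a suitable multiple of $Tw$ solves \eqref{eq:dirichlet}. If $u_1,u_2$ are two solutions, then $\mu_{u_1}\leq\mu_{u_2}$ on $\{u_1>u_2\}$, so this set is empty.

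Let $\psi$ be the homogeneous extension of $u$ to $\cC^*$, and define
\[
\Sigma=\{x\in\overline C\,;\,\psi(x)=1\}\,,\qquad
\check\psi(y)=\min_{x\in\Sigma}\langle y,x\rangle\,,\qquad
\cS=\{y\in\overline{\cC}\,;\,\check\psi(y)=1\}\,.
\]
Since the cones are nested, $\cS$ is compact and meets every ray of $\overline{\cC}$ once. Each $y\in\cS$ satisfies $y\geq u$ on $\overline P\cup\partial R$. By comparison on $R\setminus\overline P$, where $\mu_u=0$, this holds on all of $R$.

Conversely, a linear function supporting $\psi$ at a point of $\cC^*$ is non-negative on $\cC^*$. So it equals $ty$ with $t>0$ and $y\in\cS$. Both $y$ and $ty$ lie above $\psi$ and touch it at points where $\psi>0$, whence $t=1$. Thus $\cS$ is exactly the set of supporting functions of $\psi$ on $\cC^*$, and
\begin{equation}\label{eq:envelope}
\psi(x)=\min_{y\in\cS}\langle y,x\rangle\,.
\end{equation}
We use this formula to extend $\psi$ to $V$ and $u$ to $A$. The same reasoning shows that $\Sigma$ is the set of supporting functions of $\check\psi$ on $C^*$. The compact relation
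\[
G=\{(x,y)\in\Sigma\times\cS\,;\,\langle y,x\rangle=1\}
\]
projects onto both factors. Define $\check u$, $\check P$, $\check R$ from $\check\psi$, $\cC$, $C^*$ in an affine hyperplane of $V^*$ determined by a vector of $C$. Then $\check u$ is positive on $\check R$ and vanishes on $\partial\check R$. We write $\asymp$ for comparability up to positive constants.

\begin{Fac}\label{fac:measure}
We have $\mu_u\asymp1_P\,dx$ on $R$ and $\mu_{\check u}\asymp1_{\check P}\,dy$ on $\check R$.
\end{Fac}

The first statement is \eqref{eq:dirichlet}. Radial projection of $\cS$ onto the closure of $\check P$ is bi-Lipschitz. So is the map sending $y\in\cS$ to its slope, which is the projection along $\ell$: the set $\cS$ lies in the boundary of the convex set $\{\check\psi\geq1\}$, and $\ell$ is interior to the recession cone of this set. The same holds for $\Sigma$. With $|\cdot|$ denoting $n$-dimensional Hausdorff measure, the first statement therefore says that $|G(E)|\asymp|E|$ for Borel sets $E\subset\Sigma$.

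The points of $\Sigma$ which support $\check u$ at two different points form a null set $Z$. This shows that $\mu_{\check u}$ vanishes outside the closure of $\check P$. For $F\subset\cS$ we have $F\subset G(G^{-1}F)\subset F\cup G(Z)$, and $G(Z)$ is null. Hence $|G^{-1}F|\asymp|F|$, which is the second statement.

\begin{Fac}\label{fac:injective}
The relation $G$ is the graph of a homeomorphism.
\end{Fac}

Only Observation~\ref{fac:measure} will be used, so by symmetry and compactness it suffices to show that each $y_0\in\cS$ touches $u$ at just one point of $\overline P$. Suppose not, and consider the convex function $w=y_0-u\geq0$ on $A$. Let $x_0$ be an extreme point of $\{w=0\}\cap\overline R$ at which $y_0$ is maximal. Then $u(x_0)=y_0(x_0)>0$, so $x_0\in R$, and $x_0$ is an extreme point of $\{w=0\}$.

The graph of $w$ contains no line, since its slopes have positive measure. By \cite[Lemma 1]{Ca2}, for every $m\in\{w=0\}$ and $h>0$ there is an affine function $l$ with $l(m)=h$ such that
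\[
S=S_h(m)=\{w<l\}
\]
is bounded and has barycenter $m$. If $z\in S$, then also $z'=m-(z-m)/n\in S$, and $l(z)+n\,l(z')=(n+1)h$. Consequently
\begin{equation}\label{eq:small}
0\leq w<l\leq(n+1)h\qquad\text{on }S\,.
\end{equation}
The diameter of $S_h(m)$ tends to zero as $h\to0$ and $m\to x_0$. Otherwise, limits of pairs $z,z'$ would span a segment in $\{w=0\}$ with $x_0$ in its interior. In particular $x_0\in\overline P$. For if not, a small section $S_h(x_0)$ would have measure $\mu_u(S)=0$, contrary to Alexandrov's estimate for $l-w$.

By assumption there is a second point $x_1\in\overline P$ with $w(x_1)=0$. Fix $m$ in the open segment from $x_0$ to $x_1$, so close to $x_0$ that for all small $h$ the section $S=S_h(m)$ is compactly contained in $R$ and omits $x_1$. Since $w$ vanishes on the segment, we have $l(x_1)\leq0$ and therefore $l(x_0)\geq h$.

Choose affine coordinates centered at $m$ in which $S$ contains the unit ball and lies in a ball whose radius depends only on $n$. Constants $c_k$ below do not depend on $h$. By \eqref{eq:small} the slopes of $l-w$ on $\frac12S$ are bounded by $c_1h$, so $\mu_u(\frac12S)\leq c_2h^n$. Because $\overline P$ is convex and contains $m$, we have $\frac12(S\cap\overline P)\subset\frac12S\cap\overline P$. Observation~\ref{fac:measure} then gives $\mu_u(S)\leq c_3\,\mu_u(\frac12S)$. Alexandrov's estimate yields
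\[
h^n\leq(l-w)(x_0)^n\leq c_4\dist(x_0,\partial S)\,h^n\,.
\]
Hence there is $c_5>0$ such that $x_2=x_0+c_5(x_0-m)$ belongs to $S_h(m)$ for all small $h$. By \eqref{eq:small} we get $w(x_2)=0$. Then $x_0$ lies strictly between $m$ and $x_2$, although it is extreme. This proves the observation.

It follows that $\psi$ is $C^1$ on $\overline C\setminus\{0\}$, that $\nu\colon\Sigma\to\cS$ is a homeomorphism, and that $u$ is strictly concave on $\overline P$. Therefore $u$ is smooth in $P$, which gives (i)--(iii). Invariance of domain shows that $\nu$ matches the interiors and the boundaries of the two balls. The statement about $\cS$ now follows from the Legendre invariance of \eqref{eq:sphere}.

For uniqueness, let $\psi$ satisfy (i)--(iii) and extend it by \eqref{eq:envelope}. The resulting $u$ is positive on $R$ and zero on $\partial R$, and as above its supporting functions on $R$ are the elements of $\cS$. Those in $\partial\cS$ form a null set, and all the others touch $u$ in $P$. Hence $u$ solves \eqref{eq:dirichlet}, and Observation~\ref{fac:dirichlet} applies.
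\end{proof}

\section{The doubled cone}

\subsection{Reflections}
Let $C=\{\alpha_i>0\}$ and $\cC=\{v_j>0\}$ be nested polyhedral cones, with one inequality for each facet. The sphere $\partial\Sigma$ has two decompositions into closed cells,
\[
F_i=\{x\in\partial\Sigma\,;\,\alpha_i(x)=0\}\,,\qquad
F^j=\{x\in\partial\Sigma\,;\,\langle\nu(x),v_j\rangle=0\}\,.
\]
Let $\Delta\subset\partial\Sigma$ consist of the points that lie on two of the $F_i$ or on two of the $F^j$. It is a finite union of closed topological cells of dimension $n-2$. Its complement in $\partial\Sigma$ is the disjoint union of the open sets $U_{ij}=(F_i\cap F^j)\setminus\Delta$.

\begin{Lem}\label{lem:reflect}
Let $x_0\in U_{ij}$. Then $\alpha_i(v_j)<0$. With $\sigma_{ij}$ as in \eqref{eq:sigma}, the function equal to $\psi$ for $\alpha_i\geq0$ and to $\psi\circ\sigma_{ij}$ for $\alpha_i\leq0$ is a smooth solution of \eqref{eq:sphere} near $x_0$.
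\end{Lem}

\begin{proof}
All elements of $\cS$ are non-negative on $v_j$, and $y_0=\nu(x_0)$ vanishes on it. By \eqref{eq:envelope}, $y_0$ therefore touches $\psi$ at $x_0+tv_j$ for all $t\geq0$. If $\alpha_i(v_j)\geq0$, these points lie in $\overline C$ for small $t$. They are not proportional to $x_0$, since $\langle y_0,x_0\rangle=1$. This contradicts the injectivity of $\nu$.

The reflection $\sigma_{ij}$ fixes $\ker\alpha_i$ pointwise and fixes every covector that vanishes on $v_j$. In particular it fixes $\nu(x)$ for $x\in U_{ij}$, so the extended function is $C^1$ near $x_0$. Restrict it to the invariant hyperplane $\{y_0=1\}$. The restriction is $C^1$ and strictly concave on each closed side of the mirror, hence strictly concave. It solves \eqref{eq:chart} off the mirror. The mirror carries no Monge--Amp\`ere mass, because the slopes along it annihilate $v_j$. The restriction is thus a strictly concave weak solution, and so it is smooth.
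\end{proof}

Glue two copies $\Sigma_\pm$ of $\Sigma$ along their boundaries to form a sphere $S^n$, and put $M=S^n\setminus\Delta$.

\begin{The}\label{thm:double}
Let $(C,\cC)$ be a nested pair of polyhedral cones.
\begin{enumerate}[(i)]
\item $M$ carries an affine sphere structure which agrees with $\Sigma$ on both hemispheres and has finite diameter. The group $\pi_1(M)$ is free. The monodromy group is generated by the products $\sigma_{ij}\sigma_{kl}$ for which $U_{ij}$ and $U_{kl}$ are non-empty.
\item Suppose a point of $\Delta$ lies on exactly two cells of one decomposition and on exactly one cell of the other. Then the local monodromy there is a transvection.
\item The complement $B=M\times(0,1)$ of the suspension of $\Delta$ in $S^N$ carries the Monge--Amp\`ere metric \eqref{eq:horn}. Its Legendre dual is the manifold attached to $(\cC,C)$.
\end{enumerate}
\end{The}

\begin{proof}
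On the interiors of $\Sigma_\pm$ use the inclusion into $V$ as a chart. Near $U_{ij}$ use the inclusion on $\Sigma_+$ and its composition with $\sigma_{ij}$ on $\Sigma_-$. By Lemma~\ref{lem:reflect} this is an affine sphere structure. The manifold $M$ consists of two simply connected pieces glued along $\partial\Sigma\setminus\Delta$. By van Kampen's theorem $\pi_1(M)$ is free, and it is generated by loops which leave $\Sigma_+$ through one component of this set and return through another. This gives the monodromy. By \eqref{eq:chart} and the Cauchy--Schwarz inequality, the segment between $x,x'\in P$ has length at most
\begin{equation}\label{eq:length}
c\,\langle Du(x)-Du(x'),x'-x\rangle^{1/2}\leq c'\,|x-x'|^{1/2}\,,
\end{equation}
so the diameter is finite.

For (ii), let the point lie on $F_i$, $F_k$, and $F^j$. Rescale so that $\alpha_i(v_j)=\alpha_k(v_j)=-1$. The local monodromy is
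\begin{equation}\label{eq:transvection}
\sigma_{ij}\sigma_{kj}=\mathrm{I}+2\,v_j\otimes(\alpha_i-\alpha_k)\,,
\end{equation}
which is a transvection. The other case is the transpose of this one.

Finally, $\nu$ identifies $U_{ij}$ with the corresponding set for the pair $(\cC,C)$, whose reflection is the transpose of $\sigma_{ij}$. So the conormal structure on $M$ is the one attached to $(\cC,C)$, and (iii) follows from Lemma~\ref{lem:cone}.
\end{proof}

\begin{Rem}
For $N=3$ the set $\Delta$ is finite. By \eqref{eq:length} the metric completion of $M$ is $S^2$. By \eqref{eq:horn} that of $B$ is $S^3$, and the discriminant is a graph with two vertices and one edge for each point of $\Delta$.
\end{Rem}

\subsection{Integral monodromy}
Let $L\subset V$ be a lattice, and suppose that $\alpha_i\in L^*$ and $v_j\in L$. The reflection $\sigma_{ij}$ preserves $L$ if $\alpha_i(v_j)$ divides $2$. For primitive $\alpha_i$ and $v_j$ this condition is also necessary.

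\begin{The}\label{thm:integral}
\begin{enumerate}[(i)]
\item If $\alpha_i(v_j)\geq-2$ for all $i,j$, then $L$ defines a parallel lattice bundle $\Lambda\subset TB$. The manifold $X(C,\cC)=TB/\Lambda$ is a semi-flat Calabi--Yau manifold fibered by special Lagrangian tori, and the dual fibration is $X(\cC,C)$.
\item Let $L=\Z^N$, let $C$ be the positive orthant, and let $\one=(1,\dots,1)$. Let $\mathcal A\subset\Z_{\geq0}^N$ be a finite set of vectors with coordinate sum greater than $N$ which contains a multiple of each basis vector $e_j$. Then $C$ and
\[
\cC=\{y\,;\,\langle y,m-\one\rangle>0\ \text{for all}\ m\in\mathcal A\}
\]
are nested and satisfy the hypothesis of (i).
\item Let $\mathcal A=\{de_1,\dots,de_N\}$ with $d>N$. Then $\Delta$ consists of the points of $\partial\Sigma$ at which two coordinates vanish or the two largest coordinates agree. The monodromy around each top-dimensional cell of $\Delta$ is a transvection. The torsion subgroup of $H_1(X(C,\cC),\Z)$ has order $2^Nd^{N-1}(d-N)$.
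\end{enumerate}
\end{The}

\begin{proof}
By Lemma~\ref{lem:reflect}, only pairs with $\alpha_i(v_j)\in\{-1,-2\}$ occur in the atlas of $M$. Hence all transition maps preserve $L$, and their transposes preserve $L^*$. Part (i) now follows from Theorem~\ref{thm:double} and the semi-flat construction \cite{Hi}, \cite{Le}.

In (ii) the $\alpha_i$ are the coordinate functions, so $\alpha_i(m-\one)\geq-1$. The set $\cC$ contains $\one$. Let $d_je_j\in\mathcal A$, let $y$ be a non-zero element of $\overline{\cC}$, and let $s$ be its coordinate sum. Then $y_j\geq s/d_j$ for all $j$, so $s\geq s\sum 1/d_j$. Since $\sum1/d_j<1$, we get $s\geq0$. Then all $y_j\geq0$, so $s>0$, and finally all $y_j>0$. Thus the cones are nested.

In (iii) we have $v_j=de_j-\one$. By uniqueness, $\psi$ is invariant under permutations of the coordinates. Let $x\in\Sigma$, let $y=\nu(x)$, and let $x'$ arise from $x$ by exchanging $x_j$ and $x_l$. Then
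\[
(y_j-y_l)(x_l-x_j)=\langle y,x'\rangle-1\,,
\]
and this is positive unless $x'=x$, because $\nu$ is injective. If $x_j=x_l$, then $y_j=y_l$ by symmetry. So $\nu$ reverses the order of the coordinates. On $\partial\Sigma$ the least of the numbers $\langle y,v_j\rangle=dy_j-\sum_k y_k$ is zero. Therefore $F^j$ is the part of $\partial\Sigma$ on which $x_j$ is a largest coordinate. This gives the description of $\Delta$ and shows that $U_{ij}\neq\emptyset$ exactly when $i\neq j$. It also shows that Theorem~\ref{thm:double}(ii) applies outside a subpolyhedron of $\Delta$ of lower dimension.

The torus fibration has a section and $\pi_1(B)$ is free. Hence $H_1(X,\Z)$ is the sum of a free Abelian group and the group of monodromy coinvariants of $L$. Let $L'$ be the lattice spanned by the $v_j$. Its index in $L$ is $d^{N-1}(d-N)$. Every $\sigma_{ij}=\mathrm{I}+2v_j\otimes\alpha_i$ acts trivially on $L/2L'$. On the other hand, \eqref{eq:transvection} with distinct $i,j,k$ shows that $2v_j$ vanishes in the coinvariants. So the group of coinvariants is $L/2L'$, which has the stated order.
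\end{proof}

This order is strictly increasing in $d$, which completes the proof of the theorem in the introduction.

\section{Higgs bundles with simple poles}

In this section $N=3$. In a conformal coordinate $z=s+it$, a hyperbolic affine sphere $f$ with Blaschke metric $g=e^{2w}|dz|^2$ and Pick differential $Q=q\,dz^3$ satisfies
\begin{equation}\label{eq:structure}
f_{z\bar z}=\tfrac12e^{2w}f\,,\qquad f_{zz}=2w_zf_z+qe^{-2w}f_{\bar z}\,,\qquad\det(f,f_s,f_t)=e^{2w}\,.
\end{equation}
Its conormal $\nu$ satisfies the same system with $-q$ in place of $q$. The system is integrable if and only if $q$ is holomorphic and the Tzitz\'eica equation
\begin{equation}\label{eq:tz}
\triangle w=e^{2w}-2|q|^2e^{-4w}
\end{equation}
holds, and then $f$ is unique up to ${\bf SL}_3(\R)$; see \cite{LM}. Up to a constant rescaling of $Q$, equation \eqref{eq:tz} is Hitchin's equation for the Higgs bundle
\[
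K^{-1}\oplus\mathcal O\oplus K\,,\qquad\Phi=\begin{pmatrix}0&1&0\\0&0&1\\Q&0&0\end{pmatrix}.
\]
At a simple pole of $Q$ the residue of $\Phi$ is nilpotent of rank one, whereas the residues in \cite{HOP} have rank two.

Let $\tau$ be the reflection of the Riemann sphere in the boundary of the unit disk $\D$. We call $Q$ \emph{real} if $\tau^*Q=\bar Q$.

\begin{Def}
A nested pair of polyhedral cones in dimension three is \emph{transverse} if $\nu$ maps no vertex of $\Sigma$ to a vertex of $\cS$.
\end{Def}

\begin{The}\label{thm:higgs}
The Pick differential defines a bijection between
\begin{enumerate}[(i)]
\item transverse nested pairs of polyhedral cones, up to ${\bf SL}_3(\R)$, and
\item non-zero real meromorphic cubic differentials on the Riemann sphere whose poles are simple and lie on $\partial\D$, up to automorphisms of $\D$.
\end{enumerate}
The poles are the points of $\Delta$. In a conformal coordinate centered at a pole,
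\begin{equation}\label{eq:log}
g\asymp\big|\log|z|\big|\,|dz|^2\,.
\end{equation}
Exchanging the two cones replaces $Q$ by $-Q$.
\end{The}

\begin{proof}
We first solve the Tzitz\'eica equation and carry out a local computation, which we then use in both directions.

\begin{Fac}\label{fac:tz}
For $Q$ as in (ii) there is a unique solution $g$ of \eqref{eq:tz} on the complement of the poles which satisfies \eqref{eq:log}. It is invariant under $\tau$.
\end{Fac}

We use barriers, as in \cite{Lo}. Let $g_0$ be a conformal metric equal to $|\log|z||\,|dz|^2$ near the poles, with curvature $K_0$. For $g=e^{2\eta}g_0$ the equation becomes
\[
\triangle_{g_0}\eta=K_0+e^{2\eta}-2|Q|^2_{g_0}e^{-4\eta}\,.
\]
Near the poles, $K_0\asymp|Q|^2_{g_0}\asymp|z|^{-2}|\log|z||^{-3}$. Hence a large constant $k$ is a supersolution. Choose a compactly supported $\eta_1$ with $\triangle_{g_0}\eta_1>K_0+1$ near the zeros of $Q$. Then $\eta_1-k$ is a subsolution for large $k$. Solving on an exhaustion gives a bounded solution. The positive part of the difference of two bounded solutions is bounded and subharmonic on a punctured sphere, hence constant. The equation forces this constant to be zero. Invariance under $\tau$ follows from uniqueness.

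For the local computation, let $f$ solve \eqref{eq:structure} on a closed upper half-disk minus the origin. Denote by $I_-$ and $I_+$ the negative and positive real boundary intervals. Assume the following:
\begin{itemize}
\item $f$ and $\nu$ are continuous at $0$, with values $x_0$ and $y_0$;
\item $e^{2w}\in L^p$ for all $p<\infty$;
\item $f$ continues across $I_-$ by $f(\bar z)=(\mathrm{I}+2v\otimes\alpha)f(z)$ and across $I_+$ by $f(\bar z)=(\mathrm{I}+2v\otimes\alpha')f(z)$, where $\alpha(v)=\alpha'(v)=-1$.
\end{itemize}
Put
\[
a=\alpha(f)\,,\quad\beta=(\alpha-\alpha')(f)\,,\quad c=y_0(f)\,,\quad b=\nu(v)\,,\quad\check c=\nu(x_0)\,.
\]

\begin{Fac}\label{fac:corner}
The functions $\beta,c,\check c,b$ are $C^{1,\gamma}$ up to the origin. With $\kappa=\beta_s(0)$ we have
\[
a_t=\frac{\kappa}{\pi}\log\frac1{|z|}+O(1)\,,\qquad a_s=O(1)\,.
\]
\end{Fac}

All five functions are bounded solutions of $\triangle\xi=2e^{2w}\xi$. Across both intervals, $\beta,c,\check c$ are even and $b$ is odd. These four therefore extend to the punctured disk with Laplacian in $L^p$, and so to $C^{1,\gamma}$ functions on the disk. The function $a$ equals $0$ on $I_-$ and $\beta$ on $I_+$. The harmonic function
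\[
h=s-\tfrac1\pi\operatorname{Im}(z\log z)
\]
has boundary values $\max(s,0)$. Hence $a-\kappa h$ has $C^{1,\gamma}$ boundary values and Laplacian in $L^p$, so it is $C^{1,\gamma}$ up to the origin. Differentiating $h$ gives the claim.

\begin{Fac}\label{fac:forward}
For a transverse pair, the conformal structure of $M$ extends across $\Delta$. At each point of $\Delta$ the metric satisfies \eqref{eq:log} and $Q$ has a simple pole.
\end{Fac}

By duality it suffices to consider a vertex $x_0$ of $\Sigma$. It lies on two facets $\alpha,\alpha'$ of $C$, and $y_0=\nu(x_0)$ lies on a single facet $v$ of $\cC$. By Lemma~\ref{lem:reflect} we may normalize $\alpha(v)=\alpha'(v)=-1$. On the plane $\{y_0=1\}$ use the coordinates $X=\alpha$ and $Y=\alpha-\alpha'$. Near the vertex, $C$ is given by $X>\max(0,Y)$. The function $b=\nu(v)=-u_X$ vanishes on the boundary and is strictly increasing in $X$. So $(Y,b)$ maps a neighborhood of the vertex homeomorphically onto a neighborhood of $0$ in the half-plane $b\geq0$, and it is a diffeomorphism away from the vertex.

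Let $\rho=\det D^2u$, which is a constant multiple of $u^{-4}$. The partial Legendre transform in $X$ gives
\[
g=\frac{X_b}{u}\,(db^2+\rho\,dY^2)\,,\qquad X_{YY}+(\rho X_b)_b=0\,,\qquad X(Y,0)=\max(0,Y)\,.
\]
Extend $X-\max(0,Y)$ oddly and $\rho$ evenly in $b$. We obtain a bounded solution, on a punctured disk, of a divergence form equation with continuous coefficients whose right-hand side is the divergence of a bounded field. The puncture is removable because a point has zero capacity. Interior $L^p$ estimates \cite[Chapter 7]{GM} give $X\in W^{1,p}$ for all $p<\infty$.

In particular $X$, and with it $\rho$, is H\"older continuous in $(Y,b)$. By the Korn--Lichtenstein theorem, $db^2+\rho\,dY^2$ has an isothermal coordinate $z$ on the doubled disk which is a $C^1$ diffeomorphism. We choose it so that the exchange of hemispheres is $z\mapsto\bar z$. Then $e^{2w}\asymp X_b$ lies in every $L^p$, and Observation~\ref{fac:corner} applies after exchanging $\alpha$ and $\alpha'$ if necessary. Here $X=a/c$ and $Y=\beta/c$. Since $Y$ is even and belongs to a $C^1$ chart, $\kappa=Y_s(0)\neq0$. The last equation of \eqref{eq:structure} now gives
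\[
e^{2w}\asymp|X_tY_s-X_sY_t|\asymp\log(1/|z|)\,,
\]
which is \eqref{eq:log}.

On the annulus $\varepsilon/4<|z|<4\varepsilon$ the function $w$ is within a bounded distance of a constant, uniformly in $\varepsilon$. Integrating \eqref{eq:tz} against a cutoff function on this annulus shows that the integral of $|q|^2e^{-4w}$ over $\varepsilon/2<|z|<2\varepsilon$ is bounded. By the mean value inequality, $|q|=O(|z|^{-1}|\log|z||)$, so $q$ has at most a simple pole. If it had none, $\triangle w$ would lie in $L^p$. As $w=o(\log|z|)$, the function $w$ would then be bounded, contrary to \eqref{eq:log}. This proves the observation.

The exchange of hemispheres is an anticonformal involution of the resulting Riemann sphere. It is given by linear maps in the charts, so $Q$ is real. We have thus defined a map from (i) to (ii). It is injective, because $Q$ determines $g$ by Observation~\ref{fac:tz} and hence determines $f$ and $\nu$ up to ${\bf SL}_3(\R)$.

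To prove surjectivity, let $Q$ be as in (ii). Take $g$ from Observation~\ref{fac:tz} and solve \eqref{eq:structure} on $\D$. Near $\partial\D$ we use coordinates in which $\D$ is the upper half-plane. Along an arc $I\subset\partial\D$ between consecutive poles, $f(\bar z)$ solves the same linear equations as $f(z)$. Hence $f(\bar z)=\sigma f(z)$, where the linear map $\sigma$ fixes $f$ and $f_s$ and reverses $f_t$ along $I$. Write $\sigma=\mathrm{I}+2v\otimes\alpha$ with $\alpha(v)=-1$ and with $v$ a negative multiple of $f_t$. Then on $I$
\begin{equation}\label{eq:signs}
\alpha(f)=\nu(v)=0\,,\qquad\alpha(f_t)>0\,,\qquad\nu_t(v)>0\,.
\end{equation}

\begin{Fac}\label{fac:backward}
The maps $f$ and $\nu$ extend continuously to $\overline\D$. Consider their projections to the spheres of rays. At each pole, one of them maps a neighborhood homeomorphically onto a neighborhood of the vertex in a convex sector of angle less than $\pi$. The other maps a neighborhood homeomorphically onto a neighborhood of a boundary point in a half-plane.
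\end{Fac}

Center $z$ at a pole. Let $\|\cdot\|$ be the norm on $V$ and $V^*$ in which the frame $(f,e^{-w}f_s,e^{-w}f_t)$ is orthonormal. By \eqref{eq:structure}, the connection matrix of this frame has a skew part of size $O(|\nabla w|)$. Its symmetric part has size
\[
O(e^w+|q|e^{-2w})=O\big(|z|^{-1}|\log|z||^{-1}\big)\,.
\]
Integrating along radii shows that every fixed non-zero vector or covector $\xi$ satisfies
\begin{equation}\label{eq:growth}
\big|\log|z|\big|^{-k}\leq\|\xi\|\leq\big|\log|z|\big|^{k}
\end{equation}
near $0$ in the half-disk, for some $k$. Now $\|\xi\|^2=\xi(f)^2+e^{-2w}|\nabla\xi(f)|^2$ for covectors, and the same formula with $\nu$ holds for vectors. So $f$ and $\nu$ have limits $x_0$ and $y_0$ at the pole, and $\langle y_0,x_0\rangle=1$.

As $\varepsilon\to0$, the functions $w(\varepsilon z)-\frac12\log|\log\varepsilon|$ subconverge in $C^1_{loc}(\C^\times)$ to bounded harmonic functions, which are constant. Hence $|z||\nabla w|\to0$. Parallel transport around small circles therefore tends to the identity in our frame, and the local monodromy is unipotent.

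Let $(\alpha,v)$ and $(\alpha',v')$ belong to $I_-$ and $I_+$. The product of the two reflections has trace $-1+4\alpha(v')\alpha'(v)$, so $\alpha(v')\alpha'(v)=1$. Suppose $v$ and $v'$ are independent. Both lie in $\ker y_0$, so $x_0,v,v'$ is a basis. In this basis
\[
\alpha=(0,-1,\alpha(v'))\,,\qquad\alpha'=(0,\alpha'(v),-1)
\]
are proportional. After exchanging the roles of $f$ and $\nu$ if necessary, we may thus assume that $v'$ is proportional to $v$.

Observation~\ref{fac:corner} now applies, with $\alpha'$ rescaled so that $\alpha'(v)=-1$. We have $\alpha\neq\alpha'$. Otherwise all components of $f$ would be even or odd, so $f$ would be $C^1$ and $e^{2w}$ would be bounded. The functions $\beta$ and $b$ vanish at $0$. Their gradients do not, since otherwise $\|\alpha-\alpha'\|$ or $\|v\|$ would be $O(|z|^\gamma)$, contrary to \eqref{eq:growth}. By parity, this means that $\kappa\neq0$ and $b_t(0)\neq0$. By \eqref{eq:signs} both $a_t$ and $b_t$ are positive on $I_-$. Hence $\kappa>0$ and $b_t(0)>0$.

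The projection of $f$ has the affine coordinates $X=a/c$ and $Y=\beta/c$. Since $Y_s(0)=\kappa>0$, the pair $(Y,t)$ is a $C^1$ chart near $0$. Away from $0$ the map $(X,Y)$ is an immersion, so the derivative of $X$ along the lines $Y=\mathrm{const}$ has a constant sign. This sign is positive, as one sees on $I_-$. For $t=0$ we have $X=\max(0,Y)$. So $(X,Y)$ is a homeomorphism onto a neighborhood of the vertex in the convex sector $X\geq\max(0,Y)$.

For $\nu$, choose $e\in\ker y_0$ independent of $v$ and use the affine coordinates $\nu(e)/\check c$ and $b/\check c$. The pair $(s,b/\check c)$ is a $C^1$ chart near $0$. In the same way, $\nu(e)/\check c$ is strictly monotone along the lines $b/\check c=\mathrm{const}$. So the image is a neighborhood of a boundary point in the half-plane $b\geq0$. This proves the observation.

Together with \eqref{eq:signs}, it shows that $f/|f|$ maps $\overline\D$ by local homeomorphisms onto convex subsets of the round sphere. Pull back the round metric. Any two points of $\overline\D$ are joined by a shortest path, and by local convexity its image is an arc of a great circle. The locally defined homogeneous function with $\psi(f)=1$ is concave. Along the arc it therefore restricts to a positive function with $\psi''+\psi\leq0$ in the weak sense. By Sturm comparison the arc is shorter than $\pi$.

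It follows that $f/|f|$ is injective, and that its image is a convex polygon without antipodal points. Let $C$ be the cone over the interior of this polygon. The same argument for $\nu$ gives a polyhedral cone $\cC$. The function $\psi$ is now concave on $\overline C$, and its differential is $\nu$. Hence $\langle\nu(z),f(z')\rangle\geq1$ for all $z,z'\in\overline\D$, so the cones are nested. By the uniqueness in Theorem~\ref{thm:nested}, $f(\overline\D)$ is their affine sphere. The pair is transverse by Observation~\ref{fac:backward}, and its Pick differential is $Q$. This proves surjectivity. The last assertion of the theorem holds because $\nu$ has Pick differential $-Q$.
\end{proof}

\begin{Rem}
For $N=3$ the pairs in Theorem~\ref{thm:integral}(iii) are transverse. The six points of $\Delta$ are the endpoints of the three mirrors of the symmetric group. In a suitable coordinate on $\D$ they are the sixth roots of unity, and so
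\[
Q=\lambda_d\,\frac{dz^3}{z^6-1}\,,\qquad\lambda_d\in\R^\times,\quad d=4,5,\dots
\]
This one-parameter family of Higgs bundles therefore contains infinitely many members with monodromy in ${\bf SL}_3(\Z)$ and focus-focus monodromy at every puncture. Six is the least possible number of simple poles, since $K^3$ has degree $-6$ on the sphere.
\end{Rem}

\end{document}
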